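\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}

\def\Br{{\rm Br}} \def\Pic{{\rm Pic}} \def\Gal{{\rm Gal}}
\def\Hom{{\rm Hom}} \def\GL{{\rm GL}} \def\CH{{\rm CH}}
\def\ev{{\rm ev}} \def\inv{{\rm inv}} \def\sw{{\rm sw}}
\def\dlog{{\rm dlog}\,} \def\H{{\rm H}} \def\ov{\overline}
\def\A{{\mathbb A}} \def\P{{\mathbb P}} \def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}} \def\F{{\mathbb F}} \def\G{{\mathbb G}}
\def\O{{\mathcal O}} \def\sX{{\mathcal X}} \def\sE{{\mathcal E}}
\def\sL{{\mathcal L}} \def\sU{{\mathcal U}}

\title{Large primes and the Brauer--Manin obstruction on K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that on a K3 surface over a number field with semistable (Kulikov) reduction, Brauer classes whose order has no prime factor $\leq 23$ do not obstruct the Hasse principle. The bound depends neither on the field nor on the degree of the surface. For surfaces that acquire an equivariant Kulikov model over ramified extensions we give a bound that depends only on the ramification indices and on the degree of the field.
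\end{abstract}

\section{Introduction}

We study which Brauer classes can prevent a K3 surface $X$ over a number field $k$ from having a rational point. For $B\subset\Br(X)$ let $X(\A_k)^B$ be the set of adelic points orthogonal to $B$. It contains $X(k)$, and one says that $B$ obstructs the Hasse principle when $X(\A_k)^B$ is empty but $X(\A_k)$ is not. The quotient of $\Br(X)$ by the group of constant classes $\Br_0(X)$ is finite \cite{SZ1}.

Ieronymou and Skorobogatov \cite{IS} discovered that on diagonal quartic surfaces over $\Q$ classes of odd order can obstruct weak approximation but not the Hasse principle. They asked whether such classes can obstruct the Hasse principle on any K3 surface. They cannot on Kummer surfaces \cite{SZ2,CV}, but classes of order $3$ can on K3 surfaces of degree $2$ \cite{CN,BV,GLN}. We show that the phenomenon found in \cite{IS} is nevertheless a general one, once the prime $2$ is replaced by a fixed finite set of primes.

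Write $\Br(X)_{>N}$ for the group of classes whose order has only prime factors greater than $N$. A Kulikov model is a semistable model with trivial canonical class. We allow rational double points in its special fibre, see Definition \ref{kul}.

\begin{theo}\label{main}
Let $X$ be a K3 surface over a number field $k$ that has a Kulikov model at every finite place. If $X(\A_k)\neq\emptyset$, then $X(\A_k)^{\Br(X)_{>23}}\neq\emptyset$.
\end{theo}

Say that a K3 surface $X$ over a $p$-adic field $K$ has {\em Kulikov reduction of index $e$} if there are a finite Galois extension $L/K$ of ramification index $e$ and a Kulikov model of $X_L$ to which the action of $\Gal(L/K)$ extends. Such equivariant models are considered in \cite{HN}.

\begin{theo}\label{main2}
Let $X$ be a K3 surface over a number field $k$ of degree $n$, with Kulikov reduction of index at most $e$ at every finite place. Put
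$$N=\max\big(23,\ en+1,\ (e^{n/2}+1)^2\big).$$
If $X(\A_k)\neq\emptyset$, then $X(\A_k)^{\Br(X)_{>N}}\neq\emptyset$.
\end{theo}

Both results come from a local theorem. The second Chern class $c_2(X)$ is a class of zero-cycles of degree $24$ defined over the ground field. Call $\alpha\in\Br(X)$ {\em normalised} if its value on $c_2(X)$ is zero. A class of order prime to $6$ becomes normalised after subtracting a unique constant class of order prime to $6$. The special role of $c_2(X)/24$ is familiar from the work of Beauville and Voisin \cite{BVo}.

Let $K$ be a $p$-adic field with absolute ramification index $e_K$ and residue field of cardinality $q$. Call a prime $\ell$ {\em admissible} for $(K,e)$ if

(a) $\ell>\max(23,e)$;

(b) when $e>1$ and $\ell=p$, we have $e\,e_K<p-1$;

(c) when $p$ divides $e$, we have $\ell>(\sqrt q+1)^2$.

\noindent For $e=1$ this just means $\ell>23$.

\begin{theo}\label{local}
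Let $X$ be a K3 surface over $K$ with Kulikov reduction of index $e$. Let $B\subset\Br(X)$ be a finite group of normalised classes whose order is a product of admissible primes. Then the image of the evaluation map
$$\ev:X(K)\longrightarrow B^\vee=\Hom(B,\Q/\Z),\qquad \ev(P)(\alpha)=\inv\,\alpha(P),$$
is a union of subgroups. In particular, if $X(K)\neq\emptyset$, then all elements of $B$ vanish at one and the same $K$-point.
\end{theo}

\noindent{\em Proof of Theorems \ref{main} and \ref{main2}.} Put $N=23$ in the first case. In both cases every prime $\ell>N$ is admissible at every finite place. The normalised classes in $\Br(X)_{>N}$ form a group $B$ that injects into $\Br(X)/\Br_0(X)$, so $B$ is finite. Theorem \ref{local} gives a common zero of $B$ at each finite place. At an archimedean place any point is a common zero, because $|B|$ is odd. The resulting adelic point is orthogonal to $B+\Br_0(X)$, which contains $\Br(X)_{>N}$. $\Box$

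\medskip

We also obtain a general form of the dichotomy in \cite[Thm. 1.2]{IS}.

\begin{cor}
Let $X$ be as in Theorem \ref{main}, and let $\alpha\in\Br(X)$ have prime order $\ell>23$. At each place the evaluation map of $\alpha$ is either constant or onto $\frac1\ell\Z/\Z$. If it is constant at all places, then $X(\A_k)^\alpha=X(\A_k)$. Otherwise $\alpha$ obstructs weak approximation but not the Hasse principle.
\end{cor}

At a place of good reduction a class has constant evaluation when its order is prime to $p$ \cite{CS} or when $e_K<p-1$ \cite{BN}; see also \cite{Pa}. Constancy cannot be the explanation of Theorem \ref{main}: by \cite[Thm. C]{BN} every prime $p$ of good ordinary reduction gives, over a finite extension, a class of $p$-power order with non-constant evaluation. The conjectured uniform bound for $\Br(X)/\Br_0(X)$, see \cite{VA}, would not give the theorem either, since such a bound must grow with the degree of $k$.

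Our results have three limitations. First, the existence of models is a hypothesis. We expect that one value of $e$ serves for all K3 surfaces, in which case Theorem \ref{main2} would apply to all of them, but we do not prove this. Secondly, we do not claim that $23$ is optimal. Finally, as in \cite{IS}, we consider the obstruction given by the large primes alone, and not their interaction with the small ones.

Section \ref{s2} contains the geometry that we need. In Section \ref{s3} we use the work of Kato \cite{K2} and Bright and Newton \cite{BN} to show that wildly ramified classes take all possible values on each residue disc. Section \ref{s4} is the core of the paper: we determine the residues of a tame class and compute its value on $c_2(X)$. In Section \ref{s5} we find points with prescribed residues and prove Theorem \ref{local}.

\section{Kulikov models}\label{s2}

From now on $K$ is a $p$-adic field with ring of integers $\O$, uniformiser $\pi$ and residue field $\F=\F_q$, and $X$ is a K3 surface over $K$.

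\begin{defi}\label{kul}
A Kulikov model of $X$ is a proper flat algebraic space $\sX$ over $\O$, with generic fibre $X$, special fibre $Y$ and trivial relative dualising sheaf, which has the following properties. Apart from finitely many points where $\ov Y$ has a rational double point, $\sX$ is regular and $\ov Y$ is reduced with simple normal crossings. Moreover, $\ov Y$ is of one of three types:

{\rm I.} an irreducible surface whose minimal resolution is a K3 surface;

{\rm II.} a chain of surfaces $S_0,\ldots,S_\nu$ meeting in elliptic curves, where $S_0$ and $S_\nu$ are rational, and the others are ruled with the two double curves as disjoint sections;

{\rm III.} a union of rational surfaces, on each of which the double curves form a cycle of rational curves, and whose dual complex is a $2$-sphere.
\end{defi}

The list of types is the usual one, see \cite{Na,CL}; we take it as part of the definition. If $p\geq5$ and $X$ has a projective strictly semistable model with geometrically irreducible components, then the minimal model programme produces a Kulikov model, see \cite{Kaw} and \cite[\S3]{Ma}.

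We write $S$ for the minimal resolution of a component of $\ov Y$, and also call $S$ a component. Let $D\subset S$ be the union of the double curves, so that $K_S+D\sim0$. Put $U=S\setminus D$. Let $U^\circ\subset U$ be the complement of the exceptional curves of the resolution. For an oriented edge $\gamma$ of the dual complex that starts at $S$, let $D_\gamma\subset S$ be the double curve and $\bar\gamma$ the opposite edge. The triple point formula says that $D_\gamma^2+D_{\bar\gamma}^2$ is $0$ in type II and $-2$ in type III.

A ruled component in type II is obtained from a $\P^1$-bundle by blowing up points of the two sections. So its fibres are reduced chains that join the sections.

In type III each pair $(S,D)$ has a {\em toric model} \cite[Prop. 1.3]{GHK}; the proof uses only the classification of rational surfaces and works in any characteristic. This means that a sequence of blow-ups of nodes of the boundary gives a surface $S'$ which is also obtained from a smooth toric surface by successively blowing up smooth points of the boundary. Over each centre on the toric surface lies a chain of rational curves that meets the boundary of $S'$ in one smooth point. Thus $U$ contains a torus $T=\G_m^2$, and $U\setminus T$ is stratified by affine lines.

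\begin{lem}\label{bounds}
{\rm (1)} The topological Euler characteristics $\chi(U)$ are non-negative and add up to $24$. The resolution $S$ has at most $\chi(U)$ exceptional curves. If $S$ is rational, the quotient of $\Pic(S)$ by the span of the $D_\gamma$ has rank at most $\chi(U)$.

{\rm (2)} If $S$ is defined over $\F$ and $q\geq29$, then $U^\circ(\F)\neq\emptyset$.
\end{lem}
{\em Proof.} (1) Type I is clear. In type II Noether's formula gives $\chi(U)=12-D^2$ for a rational component. For a ruled one it gives $\chi(U)=-D^2$, which is the number of nodes of the fibres. In type III it gives $\chi(U)=12-\sum(3+D_\gamma^2)$, which is the number of affine lines in $U\setminus T$. The sum is $24$ by the triple point formula and Euler's formula.

For rational $S$ let $h^i$ be the Betti numbers of $U$ with compact supports. We have $h^1=0$. The number $h^3$ is the rank of the group of units of $U$ modulo constants, so $h^3\leq2$. The orthogonal complement to the $D_\gamma$ has rank at most $h^2-1=\chi(U)+h^3-2$, which gives both bounds. On a ruled component the exceptional curves are inner components of fibres, so they are not more numerous than the nodes.

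(2) If $S$ is rational or K3, then $h^2+h^3\leq27$, and Frobenius acts on $\H^2_c$ and $\H^3_c$ with eigenvalues of absolute value at most $q$. Suppose that there are $m$ exceptional curves and $r\leq m$ singular $\F$-points. The exceptional curves span an $m$-dimensional subspace of $\H^2_c$, and the number of their $\F$-points is $r$ plus the trace on this subspace. Hence $|U^\circ(\F)|\geq q^2-(27-m)q-r>0$.

If $S$ is ruled over a curve $E$ of genus $1$, then $|E(\F)|>12$, while at most $12$ fibres contain an exceptional curve. Any other fibre over an $\F$-point has an $\F$-point outside $D$, on its middle component or at its middle node. $\Box$

\medskip

Call a Kulikov model {\em split} if $\ov Y$ has no rational double points and Frobenius acts trivially on the dual complex and on the Picard groups of the rational components. In this case the toric models, with all the curves in their chains, are defined over $\F$.

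\begin{lem}\label{split}
Let $\sX$ be a Kulikov model and $\ell>23$ a prime. There is an extension $K'/K$ of degree prime to $\ell$ such that $X_{K'}$ has a split Kulikov model. Its dual complex is a uniform subdivision of that of $\sX$, and the surfaces $U$ at the old vertices are unchanged.
\end{lem}
{\em Proof.} There are at most $24$ double points and $24$ exceptional curves, so we can assume that all of them are defined over $\F$. The miniversal deformation space of a rational double point has a finite flat cover over which there is a simultaneous resolution, and the degree of this cover is the order of the Weyl group \cite{Ar,SB}. In rank at most $24$ this order is prime to $\ell$. So all double points can be resolved over an extension of degree prime to $\ell$. The singularities that this base change creates along the double curves are toric, and the standard subdivision resolves them \cite{Fr}.

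After an unramified extension of degree prime to $\ell$, Frobenius acts on the dual complex and on the Picard groups with $\ell$-power order. Suppose that its action on the dual complex is not trivial. Then the complex is a sphere, no edge is fixed, and some vertex $S$ is fixed. Hence $\ell$ divides $D\cdot C=-K_S\cdot C$ for each invariant class $C$. But $S$ has a birational $\F$-morphism to a del Pezzo surface or to a conic bundle \cite{Is}, so there is an invariant class with $1\leq-K_S\cdot C\leq9$. This is a contradiction.

Finally, a lattice of rank at most $24$ has no automorphism of order $\ell$. By Lemma \ref{bounds} the action on the Picard groups is trivial. $\Box$

\medskip

The next lemma is the combinatorial fact behind a theorem of Esnault and Wittenberg on semistable K3 surfaces over ${\mathbb C}((t))$ \cite[Thm. C]{EW}. Their argument uses the theory of complex degenerations. We give a different one that works in any characteristic.

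\begin{lem}\label{rigid}
In type {\rm III}, let $\theta$ be a function on oriented edges with values in $\Q/\Z$ or in $\ov\F$. Assume that $\theta(\bar\gamma)=-\theta(\gamma)$, that the sum of $\theta$ around each triangle is zero, and that for each component $S$
$$\sum_{\gamma\ {\rm from}\ S}\theta(\gamma)\,(D_\gamma\cdot C)=0\qquad\text{for all } C\in\Pic(S).$$
Then $\theta=0$.
\end{lem}
{\em Proof.} Composing with linear forms $\ov\F\to\F_p$ we reduce to values in $\Q/\Z$. Suppose that $\theta$ vanishes on two consecutive edges at a vertex. Taking $C=D_\gamma$ repeatedly we see that it vanishes on all edges at this vertex. It then vanishes on all adjacent triangles, and so everywhere. Thus we can assume that $\theta$ is not identically zero on any triangle or at any vertex.

Lift $\theta(\gamma)$ to $x_\gamma\in[0,1]$ so that $x_\gamma+x_{\bar\gamma}=1$. The sum of the $x_\gamma$ around a triangle is $1$ or $2$. Since $\Pic(S)$ is unimodular, the class of $L_S=\sum x_\gamma D_\gamma$ is integral. Both $L_S$ and $D-L_S$ are non-zero effective $\Q$-divisors. So neither $-L_S$ nor $K_S+L_S$ has a non-zero section, and Riemann--Roch gives
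\begin{equation}\label{rr}
0\geq\chi(\O_S(-L_S))=1+\tfrac12\big((L_S-D/2)^2-D^2/4\big).
\end{equation}
Let $v$ and $t$ be the numbers of vertices and triangles, and put $y_\gamma=x_\gamma-\frac12$, so that $y_{\bar\gamma}=-y_\gamma$. By the triple point formula,
$$\sum_S(L_S-D/2)^2=-\sum_{\rm triangles}(y_{\gamma_1}+y_{\gamma_2}+y_{\gamma_3})^2=-\frac t4,\qquad \sum_S D^2=3t.$$
Summing (\ref{rr}) over $S$ we get $0\geq v-t/2=2$, a contradiction. $\Box$

\medskip

For a split model let $\sE=\Omega^1_{\sX/\O}(\log Y)$. This vector bundle restricts to $\Omega^1_X$ on $X$ and to $\Omega^1_S(\log D)$ on $S$.

\begin{cor}\label{noforms}
For a split model with $p>3$ we have $\H^0(Y,\sE)=0$. In type {\rm II} we also have $\H^0(S_0,\Omega^1(\log D))=0$.
\end{cor}
{\em Proof.} Type I is \cite{RS}. In type III the residues of a section along the $D_\gamma$ satisfy the conditions of Lemma \ref{rigid}, the last one by the residue theorem. So the section is regular on each rational surface $S$, and is zero.

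In type II there is a curve class $C$ on $S_0$ with $C\cdot D\in\{2,3\}$. By the residue theorem a logarithmic $1$-form on $S_0$ is regular, hence zero. A logarithmic form on a ruled component that vanishes along one double curve has no residue along the other. So it comes from the base curve, and is zero. We conclude by induction along the chain. $\Box$

\section{Wild classes}\label{s3}

Consider a regular model, not necessarily proper, whose special fibre $Y$ is reduced with simple normal crossings. To a Brauer class $\alpha$ of the generic fibre and a component $S$, Kato attaches the Swan conductor $\sw_S(\alpha)\geq0$. It depends only on the $p$-primary part of $\alpha$. We use the following facts, for the first two of which see also \cite[\S2]{BN}. They are \'etale local, so they apply to algebraic spaces.

\smallskip

(K1) \cite[Prop. 6.1]{K2} If $\sw_S(\alpha)=0$, then over the henselisation at $S$
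$$\alpha=\beta_S+(\rho_S,\pi)$$
for unique $\beta_S\in\Br(\F(S))$ and $\rho_S\in\H^1(\F(S),\Q/\Z)$, identified with their unramified lifts. We call $\rho_S$ the residue. A $p$-primary class has conductor $0$ exactly when an unramified extension of the henselisation splits it.

(K2) \cite[\S\S5--6]{K2} If $\sw_S(\alpha)\leq n$, where $n\geq1$, there is a refined conductor $\pi^{-n}(a+b\wedge\dlog\pi)$, with $a\in\Omega^2_{\F(S)}$ and $b\in\Omega^1_{\F(S)}$. It is additive in $\alpha$, and vanishes exactly when $\sw_S(\alpha)<n$. We have $db=\pm na$. Under a tame extension the conductor is multiplied by the ramification index and the refined conductor is pulled back. A class of order $p$ has conductor at most $pe_K/(p-1)$.

(K3) \cite[Thm. 7.1, Prop. 7.3]{K2} Let $\omega^1$ be the locally free sheaf of absolute logarithmic differentials on $Y$, so that $\omega^1|_S=\Omega^1_S(\log D)\oplus\O_S\,\dlog\pi$. Put $\omega^2=\wedge^2\omega^1$ and $R=\sum\sw_S(\alpha)S$. The refined conductors glue to a regular section of $\omega^2\otimes\O(R)$ on the support of $R$.

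(K4) \cite[Thm. B (1)]{BN} Let $y$ be an $\F$-point of $S$ that is smooth on $Y$. On each ball of $\O$-points that reduce to $y$ and are congruent modulo $\pi^n$, the function $\inv\,\alpha$ is a constant plus $\frac1p{\rm Tr}_{\F/\F_p}b_y(\xi)$. Here $\xi$ is the tangent vector given by the point modulo $\pi^{n+1}$. So if $b_y\neq0$, the function $\exp(2\pi i\,\inv\,\alpha)$ has mean zero on the residue disc of $y$.

\begin{prop}\label{wild}
Let $\sX$ be a Kulikov model, let $p>23$, and suppose that $n=\sw_S(\alpha)\geq1$. Then $p$ divides $n$, the form $a$ has no zeros on $U^\circ$, and $e_K\geq p-1$. If $\sX$ is split, then $\alpha$ has conductor $n$ along every component.
\end{prop}
{\em Proof.} First let $\sX$ be split, and take $S$ with the largest conductor $n$. Multiplying the section in (K3) by $\pi^n$ gives a section of $\omega^2$ on all of $Y$. It is non-zero precisely on the components of conductor $n$. There is an exact sequence
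$$0\to\sE|_Y\to\omega^2\to\wedge^2\sE|_Y\cong\O_Y\to0.$$
By Corollary \ref{noforms} the image of our section in $\O_Y$ is a non-zero constant. So all conductors equal $n$, and $a$ generates $\Omega^2_S(\log D)$ for each $S$.

Now use $db=\pm na$. In type I, and on $S_0$ in type II, we have $b=0$. In type III the double residue at a node of $D$ is zero for $db$ and non-zero for $a$. Hence $p$ divides $n$.

For an arbitrary model these two conclusions follow by (K2) from Lemma \ref{split} with $\ell=p$. Finally, replace $\alpha$ by a $p$-primary multiple with $\sw_S(\alpha)>0=\sw_S(p\alpha)$. It has order $p$ over the strict henselisation, so $p\leq\sw_S(\alpha)\leq pe_K/(p-1)$. $\Box$

\begin{lem}\label{blow}
Let $\sU$ be smooth of relative dimension $2$ over $\O$, with special fibre $S$. Suppose that $n=\sw_S(\alpha)\geq3$, and that $a_y\neq0$ and $b_y=0$ at an $\F$-point $y$. Let $E=\P^2$ be the exceptional divisor of the blow-up of $\sU$ at $y$, and $C\subset E$ the line where it meets the strict transform $S'$ of $S$. Then $\sw_E(\alpha)=n-2$. On $E\setminus C=\A^2$ the form $a_E$ has no zeros, and the coefficients of $b_E$ have degree at most $1$.
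\end{lem}
{\em Proof.} The blow-up is semistable, so (K3) applies. Put $\delta=n-\sw_E(\alpha)$. As logarithmic forms on $S'$, the form $a$ vanishes along $C$ to order exactly $2$, and $b$ to order at least $2$. By (K3) both vanish to order at least $\delta$. Hence $\delta\leq2$ and $\sw_E(\alpha)\geq1$. By (K3) again, $a_E$ and $b_E$ are sections of $\Omega^\bullet_E(\log C)(\delta C)$, not both zero.

If $\delta\leq1$, the glued section vanishes on $C$. Then $a_E$ and $b_E$ are logarithmic forms on $(\P^2,C)$, so they are zero, a contradiction. Thus $\delta=2$. The image of the glued section in relative $2$-forms is now non-zero on $C$, so $a_E$ is a non-zero section of $\Omega^2_E(3C)\cong\O_E$. The sections of $\Omega^1_E(\log C)(2C)$ are the forms with coefficients of degree at most $1$. $\Box$

\begin{prop}\label{disc}
Let $\sX$ be a Kulikov model, let $p>23$, and let $y\in U^\circ(\F)$. Let $B\subset\Br(X)$ be a finite group and $B_0=\{\alpha\in B:\sw_S(\alpha)=0\}$. The restriction of $\ev$ to $B_0$ is constant on the residue disc of $y$, and every character of $B$ that extends this constant is a value of $\ev$ on the disc.
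\end{prop}
{\em Proof.} The first claim is \cite[Thm. A (3)]{BN}. Let $\alpha$ have conductor $n\geq1$, so that $p$ divides $n$. We claim that the mean of $\exp(2\pi i\,\inv\,\alpha)$ over the disc has absolute value at most $q^{-n/3}$.

If $b_y\neq0$ the mean is zero by (K4). Otherwise apply Lemma \ref{blow}. The disc is the union of $q^2$ smaller discs indexed by $\A^2(\F)$, and only the zeros of $b_E$ contribute. At each of these we apply the lemma again, and so on. At step $s$, where $1\leq s\leq(n-1)/2$, the conductor is $n-2s$. If $p\nmid s$, then $db_E=\pm(n-2s)a_E\neq0$. In this case $b_E$ has at most $q$ zeros in $\A^2(\F)$, so the measure of the contributing set is divided by at least $q$. There are at least $n/3$ such steps, which proves the claim.

By Proposition \ref{wild} the filtration of $B$ by the conductor jumps only at multiples of $p$, and $\alpha\mapsto a_y$ embeds each graded piece in $\F$. So at most $q^m$ elements of $B/B_0$ have conductor $pm$. By orthogonality of characters, the proportion of the disc on which $\ev$ equals the given character is at least
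$$\frac1{[B:B_0]}\Big(1-\sum_{m\geq1}q^{m-pm/3}\Big)>0.\qquad\Box$$

\section{Tame classes and the second Chern class}\label{s4}

In this section $\sX$ is split, $\ell>23$ is a prime, and $\alpha$ is an $\ell$-primary class of conductor $0$ along every component. The case $\ell=p$ is allowed. For an unramified character $\rho$ and a zero-cycle $z$ we write $\rho(z)$ for the sum, with multiplicities, of the values of $\rho$ on the Frobenius elements of the points of $z$.

\subsection{Local structure}

Let $y\in Y$ be a closed point with henselian local ring $R_y$ on $\sX$, and let $s_i$ be equations of the components through $y$. If $\ell\neq p$, absolute purity shows that over $R_y[1/\pi]$ the class $\alpha$ is a combination of symbols $(s_i,s_j)$ and of classes $(\chi_i,s_i)$ with $\chi_i$ unramified. So $\rho_S$ and $\beta_S$ are unramified on $U$. Let $r_\gamma\in\Q_\ell/\Z_\ell(-1)$ be the residue of $\rho_S$ along $D_\gamma$. Then $r_{\bar\gamma}=-r_\gamma$. Restricting $\rho_S$ to curves gives
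\begin{equation}\label{r1}
\sum_{\gamma\ {\rm from}\ S}r_\gamma\,(D_\gamma\cdot C)=0\qquad\text{for all }C\in\Pic(S).
\end{equation}

\begin{lem}\label{loctriv}
Suppose that $\ell=p$, or that all $r_\gamma$ vanish. Then each $\rho_S$ is unramified on $S$, and over $R_y[1/\pi]$ we have $\alpha=\sum(\rho_{S_i}(y),s_i)$. If $C\subset S$ is an irreducible curve not contained in $D$, and $S_\gamma$ denotes the end of $\gamma$, then
\begin{equation}\label{r2}
\sum_{\gamma\ {\rm from}\ S}(\rho_{S_\gamma}-\rho_S)(C\cap D_\gamma)=0.
\end{equation}
Moreover,
\begin{equation}\label{r3}
\inv\,\alpha(c_2(X))=\sum_S\rho_S\big(c_2(\Omega^1_S(\log D))\big).
\end{equation}
\end{lem}
{\em Proof.} The first claim needs proof only for $\ell=p$. Let $R$ be the henselian local ring of $\sX$ at the generic point of a curve $C\subset S$. Choose parameters $s,t$ such that $s$ defines $S$ and $Y$ is contained in $st=0$. For $u\in1+tR$ and $w\in R[1/t]^*$ consider the class $\alpha\cup u\cup w$ in the Kato complex of $R$ \cite[Prop. 1.7]{K1}. Its residue at $t$ is zero, because $\alpha\cup u$ vanishes over the henselisation there. So its only residue is $\pm\rho_S\cup u\cup w$, at $s$. Therefore this element has zero residue in $\Br(\F(C))$.

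Suppose that $\rho_S$ has conductor $n\geq1$ along $C$, with refined conductor $t^{-n}(\eta+f\,\dlog t)$. Take $u=1+t^nz$, and let $w$ be $t$ or a unit. Up to sign the last residue is the class of $z\eta$ or of $zf\,\dlog w$, respectively. These give all of $\Br(\F(C))[p]\neq0$, a contradiction. So $\rho_S$ is unramified in codimension $1$, and hence on $S$.

The class $\alpha-\sum(\rho_{S_i}(y),s_i)$ has conductor and residue zero along each component. By purity \cite{Ce} it lies in $\Br(R_y)=0$. It follows that near $y$ the class $\beta_S$ is the sum of the classes $(\rho_{S_i}(y)-\rho_S(y),s_i)$ for $S_i\neq S$. Thus (\ref{r2}) is the reciprocity law for the restriction of $\beta_S$ to $C$.

Consider the homomorphism $\CH_1(\sX)\to\Q/\Z$ given by $Z\mapsto\sum_S\rho_S(Z\cdot S)$; for Chow groups of algebraic spaces see \cite{St}. By the local formula it sends a horizontal curve $Z$ to $\inv\,\alpha(Z_K)$. It kills vertical curves by (\ref{r2}), since $Y$ is a principal divisor. Its value on $c_2(\sE)$ gives (\ref{r3}). $\Box$

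\subsection{Types I and II}

\begin{prop}\label{II}
Let $\alpha$ be normalised. In type {\rm I} its residue is zero. In type {\rm II} use the rulings to identify all double curves with one curve $E$. Then there is a class $\sigma\in\H^1(E,\Q/\Z)$ such that $\nu\sigma=0$, the residues on $S_0$ and $S_\nu$ are zero, and the residue on $S_i$ is the pullback of $i\sigma$ for $0<i<\nu$. No non-zero multiple of $\sigma$ is geometrically trivial, and $\sigma$ vanishes at each point that lies under a reducible fibre.
\end{prop}
{\em Proof.} In type I the surface $\ov Y$ is simply connected. So the residue is constant, and it is zero by (\ref{r3}).

In type II choose a class $C_0$ on $S_0$ with $C_0\cdot D\in\{2,3\}$. If $\ell\neq p$, apply (\ref{r1}) to $C_0$ and then to the fibres of the rulings. This shows that all $r_\gamma$ vanish. So Lemma \ref{loctriv} applies. The residue $\rho_i$ on $S_i$ is constant for $i=0,\nu$, and comes from $E$ otherwise. Subtract a constant class from $\alpha$ to make $\rho_0=0$. We shall see that the new class is normalised, so that it is the original one.

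Put $\sigma=\rho_1$. For the smooth fibres, (\ref{r2}) says that $\rho_{i+1}-2\rho_i+\rho_{i-1}$ vanishes at almost all closed points of $E$. Hence $\rho_i=i\sigma$. For an end component of a reducible fibre over $x$ it says that $\sigma(x)=0$. For $C_0$ it says that $\sigma$ vanishes on a divisor of degree $2$ or $3$. So any constant multiple of $\sigma$ is zero, and in particular $\nu\sigma=\rho_\nu=0$.

On a ruled component the pullback of a non-zero $1$-form on $E$ is a section of $\Omega^1(\log D)$ that vanishes only at the nodes of the fibres. So every term on the right of (\ref{r3}) is zero. $\Box$

\subsection{Type III}

Orient the sphere. For $\ell\neq p$ let $c$ be the sum of the $r_\gamma$ around an oriented triangle. At the corresponding triple point we can write $\pi=s_1s_2s_3$. Substituting $s_1=\pi/s_2s_3$ in the local expression of $\alpha$, we see that $c$ is the double residue of $\beta_{S_1}$ at this point, up to a universal sign.

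On the torus $T\subset S$, with coordinates $x_1,x_2$, the class $\beta_S$ is a multiple of the symbol $(x_1,x_2)$ plus terms $(\chi_i,x_i)$ with $\chi_i$ constant. So its oriented double residue is the same at all nodes of $D$. Therefore $c=c(\alpha)$ does not depend on the triangle. For $\ell=p$ we put $c(\alpha)=0$.

\begin{prop}\label{III}
Let $\alpha$ be normalised, and let $d$ be the order of $c(\alpha)$. For each component $S$ we have $d\rho_S=0$. No non-zero multiple of $\rho_S$ is geometrically trivial, and $\rho_S$ vanishes at every closed point of $U\setminus T$.
\end{prop}
{\em Proof. Step 1: the case $d=1$.} If $\ell\neq p$, then (\ref{r1}) and Lemma \ref{rigid} show that all $r_\gamma$ vanish. By Lemma \ref{loctriv} each $\rho_S$ is unramified on a rational surface, so it is a constant. By (\ref{r2}) we can apply Lemma \ref{rigid} to the differences $\rho_{S_\gamma}-\rho_S$. So these constants are equal, and they are zero by (\ref{r3}).

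\smallskip

{\em Step 2: completing the square.} Now let $d>1$, so that $\ell\neq p$ and $\mu_d\subset\F$. Fix an isomorphism $\mu_d\cong\Z/d$. By Step 1 the class $d\alpha$ vanishes over every $R_y[1/\pi]$. Thus $d\rho_S=0$ and $d\beta_S\in\Br(S)=0$. After multiplying $x_1$ and $x_2$ by constants we have on $T$
\begin{equation}\label{normal}
\beta_S=u\,(x_1,x_2)_d,\qquad \rho_S=\kappa_S\,x_1^{i}x_2^{j}\ \bmod d\text{-th powers},
\end{equation}
where $u\in(\Z/d)^*$ and $\kappa_S\in\F^*/\F^{*d}$.

We claim that $\kappa_S$ does not depend on $S$. Let $y\in S$ be a triple point. The cohomology of $R_y[1/\pi]$ with coefficients in $\Z/d$ is the exterior algebra on $s_1,s_2,s_3$ and a generator of $\F^*$. It maps isomorphically to the cohomology of the three-dimensional local field of a flag $y\in D_\gamma\subset S$. There $x_1,x_2,\pi$ and a generator of $\F^*$ form another basis. By (\ref{normal}),
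$$\alpha\cup\alpha=2\,\beta_S\cup\rho_S\cup\pi=2\,\kappa_S\cup\alpha\cup\pi.$$
Multiplication by $\alpha\cup\pi=u\,x_1\cup x_2\cup\pi$ is injective on $\F^*/\F^{*d}$. So $\kappa_S$ is determined by the restriction of $\alpha$ to $R_y[1/\pi]$, and is the same for the three components through $y$. This proves the claim.

Subtract the constant class $(\kappa_S,\pi)_d$ from $\alpha$, so that all $\kappa_S=1$. We prove the proposition for the new class, and show in Step 4 that it is normalised, so that it is the original one. The residue $\rho_S$ is now a monomial, so any geometrically trivial multiple of it is zero.

\smallskip

{\em Step 3: vanishing on the chains.} By repeatedly blowing up triple points we obtain a regular model $h:\sX'\to\sX$ in which the strict transform $S'$ of each $S$ maps to a toric surface as in Section \ref{s2}. Its reduced special fibre $Y'$ has simple normal crossings. Let $Z\subset Y'$ be the union of all the chains contracted by these maps.

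Consider a chain attached to a boundary curve $C\subset S'$. Choose a basis $z,w$ of the monomials in $x_1,x_2$ such that $z$ restricts to a coordinate on $C$ and $w$ vanishes simply along $C$. Then $z$ is a unit near the chain, with constant value $z_0$ on it. The function $w$ vanishes simply along the first exceptional curve of the chain, and $\beta_S$ and $\rho_S$ are unramified along this curve. Since $\beta_S=\pm u(z,w)_d$, we get $z_0\in\F^{*d}$. We also get that $\rho_S$ is a power of $z$.

So $\beta_S$ and $\rho_S$ vanish over the henselisation of $S'$ at each closed point $y$ of the chain. In particular, $\rho_S$ vanishes on $U\setminus T$. It also follows that $\alpha$ is zero over $R'_y[1/\pi]$, where $R'_y$ is the henselian local ring of $\sX'$. Indeed, let $s$ be an equation of $S'$, and $t$ an equation of the other component through $y$, if there is one. Then $\alpha$ is a combination of $(\chi,s)$, $(s,t)$ and $(\chi',t)$. The vanishing of $\rho_S$ kills the first two terms, and that of $\beta_S$ kills the third.

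\smallskip

{\em Step 4: the Chern class is supported on the chains.} Let $M$ be the order of $\alpha$. We claim that $c_2(h^*\sE)$ is zero in $\H^4(Y'\setminus Z,\mu_M^{\otimes2})$.

On $S'\setminus Z$ the bundle $h^*\sE$ has the frame $\dlog x_1,\dlog x_2$. On a component contracted by $h$ it has a constant frame. Its restriction to a boundary curve $C\subset S'$ is an extension of $\O_C$ by $\O_C\,\dlog z$, which splits. The frame $\dlog z,\dlog w$ differs from the one given by a splitting by a unipotent triangular matrix. Thus on each double curve the transition function between the frames of the two adjacent components is a map to $\GL_2$ that factors through an affine space over $\F$.

Let $Y_\bullet$ be the semi-simplicial scheme formed by the components, double curves and triple points of $Y'\setminus Z$. It computes the cohomology of $Y'\setminus Z$. The transition functions define a morphism $Y_\bullet\to B_\bullet\GL_2$, and our class is the pullback of the universal one. Compare the two spectral sequences. The term of our class in $\H^4(Y_0)$ factors through $\H^4(\F)=0$. The next one, in a subquotient of $\H^3(Y_1)$, factors through groups $\H^3(\A^m_\F)=0$. The last one lies in a quotient of $\H^2(Y_2)=0$. This proves the claim. So $c_2(h^*\sE)$ comes from $\H^4_Z(Y',\mu_M^{\otimes2})$.

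Let $j:X\to\sX'$ be the inclusion and $\Psi=(Rj_*\mu_M)|_{Y'}$. Lift $\alpha$ to $\H^2(X,\mu_M)=\H^2(Y',\Psi)$. We show that its restriction to $Z$ comes from $\H^2(Z,\mu_M)$. The obstructions lie in $\H^0(Z,R^2j_*\mu_M)$ and in
$$\H^1(Z,R^1j_*\mu_M)=\bigoplus_W\H^1(Z\cap W,\Z/M),$$
where $W$ ranges over the components of $Y'$. The sheaf $R^2j_*\mu_M|_Z$ is supported at finitely many $\F$-points. Each connected component of $Z\cap W$ is an $\F$-point or a chain of curves $\P^1_\F$. So both obstructions are detected at $\F$-points, and they vanish by Step 3.

The value $\alpha(c_2(X))$ is the cup-product of $\alpha$ and $c_2(X)$ in $\H^6(X,\mu_M^{\otimes3})\cong\Br(K)[M]$. It can be computed by the pairing
$$\H^4_Z(Y',\mu_M^{\otimes2})\times\H^2(Z,\Psi)\longrightarrow\H^6(Y',\Psi\otimes\mu_M^{\otimes2}).$$
Therefore it comes from $\H^6(Y',\mu_M^{\otimes3})$. This group is zero, since a surface over a finite field has cohomological dimension at most $5$. $\Box$

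\section{Proof of Theorem \ref{local}}\label{s5}

\subsection{Preliminaries}\label{prelim}

Enlarging $L$ by an unramified extension, we can assume that $L$ is unramified over a totally ramified extension $K_1/K$ of degree $e$. The given model descends to a Kulikov model $\sX$ of $X_{K_1}$, with special fibre $Y$ over $\F$. The inertia group $I\subset\Gal(L/K)$ acts on $\ov Y$. Passing from $K$ to $K_1$ multiplies $\ev$ by $e$, which is prime to $|B|$. So we can compute conductors, residues and invariants over $K_1$.

Let $P\in X(K)$. We have to find a subgroup of $B^\vee$ that contains $\ev(P)$ and lies in the image of $\ev$. Since $\sX$ is regular along the double curves, $P$ reduces to a point $y$ on a single component $S$. This component is defined over $\F$ and is stable under $I$. Let $B_0\subset B$ be the group of classes of conductor $0$ along $S$.

Take an $\ell$-primary class in $B_0$ and pass to the split model of Lemma \ref{split}. By Proposition \ref{wild} the class has conductor $0$ along all its components. Its residue on $U$ is multiplied by an integer prime to $\ell$ and restricted to a constant field extension of degree prime to $\ell$. The invariant $c$, being a double residue of $\beta_S$, does not change. A complete rational curve in $U$ lies in a reducible fibre if $S$ is ruled, and meets $U\setminus T$ in type III. So Propositions \ref{II} and \ref{III} give the following facts for all $\alpha\in B_0$.

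\smallskip

(i) The residue $\rho_S(\alpha)$ is unramified on $U$, and is zero if it is geometrically trivial. At a point reducing to $y'\in U^\circ(\F)$ the invariant of $\alpha$ is $\rho_S(\alpha)(y')$.

(ii) The residue vanishes on $U\setminus U^\circ$. If $y$ is a rational double point, then $\alpha(P)=0$.

(iii) If the residue is not zero, then either the model is of type III and $c(\alpha)\neq0$, or $S$ is a ruled component in type II. In the latter case $S$ is not the middle component of the chain, because $\nu\sigma=0$ and $\sigma$ has odd order.

\smallskip

Let $H\subset B_0^\vee$ be the annihilator of the kernel of $\rho_S:B_0\to\H^1(U,\Q/\Z)$. By (i) and (ii) the restriction of $\ev(P)$ to $B_0$ lies in $H$.

\subsection{Points with prescribed residues}

The order of $H$ can be as large as $q+1$, so we use class field theory and a congruence instead of the Lang--Weil estimate.

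\begin{prop}\label{points}
If $H\neq0$, then the map $U^\circ(\F)\to H$ defined by the residues is surjective, and $|H|\leq(\sqrt q+1)^2$.
\end{prop}
{\em Proof. Type II.} By (iii) Frobenius does not reverse the chain. So the two sections of $S\to E$ are defined over $\F$. The non-zero residues come from geometrically non-trivial characters on $E$. By class field theory they are non-trivial on $\Pic^0(E)$, under which $E(\F)$ is a torsor. Hence $E(\F)\to H$ is surjective, which also gives the bound. In the fibre over an $\F$-point take the component that meets a given section. It has $q+1\geq3$ points over $\F$, and at most two of them lie outside $U^\circ$.

{\em Type III.} Let $\varepsilon=\pm1$ describe the action of Frobenius on the orientation of the sphere, or equivalently of the cycle $D$. The group $c(B_0)$ is cyclic. Since $\alpha$ is Galois invariant, $c(\alpha)$ is killed by $q-\varepsilon$. By (iii) the group $\rho_S(B_0)$ is a quotient of $c(B_0)$. So it is cyclic of some order $m\geq29$, and
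$$q\equiv\varepsilon\pmod m.$$
In particular, $m\leq q+1$.

A non-zero residue $\rho$ defines a tame local system of rank $1$ on $U$. By (i) it is geometrically non-trivial, so it has no cohomology on $T$. The complement $U\setminus T$ is stratified by affine lines. Hence each eigenvalue of Frobenius on its compactly supported cohomology is $q$ times a root of unity. So the algebraic integer $\sum_{x\in U(\F)}\exp(2\pi i\rho(x))$ is divisible by $q$. On the other hand,
$$|U(\F)|=|S(\F)|-|D(\F)|\equiv1-(1-\varepsilon)=\varepsilon\pmod q.$$
If $N_\chi$ is the number of points of $U(\F)$ that map to $\chi\in H$, we conclude that $mN_\chi\equiv\varepsilon\bmod q$. Thus $N_\chi>0$. For $\chi\neq0$ these points lie in $U^\circ$, by (ii).

Suppose that no point of $U^\circ(\F)$ maps to $0$. Let $r\leq24$ be the number of rational double points of our component that are defined over $\F$. The number of $\F$-points over each of them is $1$ modulo $q$. Hence $mr=\varepsilon+jq$ for an integer $j$. This forces $r\geq1$ and $j\geq1$. Reducing modulo $m$ we get $j\equiv-1$. So both $j$ and $q$ are at least $m-1$, and $mr\geq(m-1)^2-1$. This gives $r\geq m-2\geq27$, a contradiction. $\Box$

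\subsection{The action of inertia}

\begin{prop}\label{inertia}
Suppose that $p\nmid e$, and that $\alpha(P)\neq0$ for some $\alpha\in B_0$. Then $I$ acts trivially on $S$.
\end{prop}
{\em Proof.} We can take $\alpha$ to be $\ell$-primary. Put $\rho=\rho_S(\alpha)$. By (i) and (ii) we have $y\in U^\circ$ and $\rho(y)\neq0$, and $\rho$ is geometrically non-trivial. Since $P$ and $\alpha$ are defined over $K$, the group $I$ fixes $y$ and the geometric class of $\rho$. Suppose that $g\in I$ acts on $S$ as an automorphism of prime order $m$. Then $m\neq p$ and $m\leq e<\ell$.

{\em Type II.} On the base $E$ of the ruling $g$ fixes a point and a class of order $\ell$ in $\H^1(\ov E,\Q/\Z)$. If $g\neq1$ on $E$, then $g-1$ is an isogeny of degree at most $4$, which is impossible. By (iii), $g$ preserves both sections. So it acts on the smooth fibres of $U\to E$, which are torsors under $\G_m$, as multiplication by a fixed root of unity. By Proposition \ref{II} the point $y$ lies on such a fibre. So this root of unity is $1$, a contradiction.

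{\em Type III.} Since $c(\alpha)\neq-c(\alpha)$, the element $g$ preserves the orientation of $D$. Hence it preserves the $2$-form on $S$ with poles along $D$. As $m\neq p$, it has only finitely many fixed points in $U$.

Extend $\F$, by a degree prime to $\ell$, so that it contains $\mu_m$ and the residue field of the split model. Then $g$ is defined over $\F$. Let $\Lambda$ be a finite field of characteristic $m$ with enough roots of unity, and let $\sL$ be the $\Lambda$-local system of rank $1$ on $U$ given by a faithful character of the covering defined by $\rho$. We make $\sL$ equivariant for $G=\langle g\rangle$ by letting $G$ act trivially on the stalk $\sL_y$.

The system $\sL$ has no cohomology on $T$. By Proposition \ref{III} it is trivial over $\F$ on the affine lines that make up $U\setminus T$. So the only eigenvalue of Frobenius on $\H^*_c(\ov U,\sL)$ is $q$, which equals $1$ in $\Lambda$. The same is then true of $\H^i(G,R\Gamma_c(\ov U,\sL))$. For large $i$ the open set on which $G$ acts freely contributes nothing to this group. So it has the non-zero direct summand $\H^i(G,\sL_y)$, on which Frobenius acts as it does on $\sL_y$. Hence $\rho(y)=0$, a contradiction. $\Box$

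\subsection{End of proof}

{\em The case $e=1$.} Let $\widetilde H\subset B^\vee$ be the inverse image of $H$. It is a subgroup containing $\ev(P)$. If $B=B_0$ and $H=0$, then $\ev(P)=0$ and we are done. Otherwise $U^\circ(\F)\to H$ is surjective. This follows from Proposition \ref{points} if $H\neq0$. If $H=0$ and $B\neq B_0$, then $q\geq p\geq29$, and it follows from Lemma \ref{bounds} (2). Each point of $U^\circ(\F)$ lifts to a $K$-point by Hensel's lemma. Using Proposition \ref{disc} when $B\neq B_0$, we see that $\widetilde H$ lies in the image of $\ev$.

{\em The case $e>1$.} Condition (b) and Proposition \ref{wild}, applied over $K_1$, show that $B=B_0$. We can assume that $\ev(P)\neq0$, so that $H\neq0$. Condition (c) and the bound in Proposition \ref{points} imply that $p\nmid e$. By Proposition \ref{inertia} the group $I$ acts trivially on $S$. Averaging over $I$ gives invariant local coordinates at each point of $U^\circ$. Hence the quotient by $\Gal(L/K)$ of the corresponding open part of the model is smooth over $\O$, with special fibre $U^\circ$. So each point of $U^\circ(\F)$ lifts to a $K$-point of $X$. By Proposition \ref{points} the image of $\ev$ contains $H$. $\Box$

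\end{document}
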